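# Radiative deceleration of solitons in the discrete nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that moving solitons of the cubic discrete nonlinear Schrödinger equation on $h\mathbb Z$ survive for exponentially long times and slow down by emitting radiation. For an open set of initial data we follow the soliton until its speed has dropped to an arbitrarily small fraction of its initial value. The deceleration at speed $v$ is $\exp(-2\pi^2/h+\pi\sqrt{2\pi v/h})$, up to a power of $h$. No nonvanishing condition on a Stokes constant or Fermi golden rule coefficient is assumed.

## 1. Introduction

Consider
$$i\partial_tu+\Delta_hu+|u|^2u=0,\qquad \Delta_hu(x)=\frac{u(x+h)-2u(x)+u(x-h)}{h^2},\qquad x\in h\mathbb Z, \tag{1.1}$$
with $\|u\|^2=h\sum|u(x)|^2$. The continuum limit has the solitons
$$e^{i\omega t}\psi_{m,v}(x-vt),\qquad \psi_{m,v}(x)=\sqrt2\,m\,e^{ivx/2}\operatorname{sech}(mx),\qquad \omega=m^2+v^2/4.$$

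**Previous results.** Bernier and Faou [BF] constructed approximate traveling waves of (1.1) within $O(h^2)$ of these solitons. They proved stability for times of order $h^{-1}$ under $H^1$ perturbations, $h^{-2+\delta}$ under smooth perturbations, and $h^{-2}$ for prepared data. They remark that stability for exponentially long times is expected. They also record as an open problem the numerically observed slowing down of the soliton, which is attributed to the Peierls–Nabarro barrier.

Radiative deceleration was described for lattice kinks by Peyrard and Kruskal [PK]. For (1.1), in a different velocity regime, Oxtoby and Barashenkov [OB] derived it by formal exponential asymptotics with a numerically computed Stokes constant. Jenkinson and Weinstein [JW] proved that the static energy barrier is exponentially small. I know of no rigorous result on these moving solitons beyond time $h^{-2}$, and of no proof that they decelerate.

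**Theorem 1.** *Fix $0<v_1<v_0$ and put*
$$\Phi_h(v)=\frac{2\pi^2}{h}-\pi\sqrt{\frac{2\pi v}{h}}.$$
*For all small $h$ there exist a time $T$, smooth functions $\theta,y,m,v$ on $[0,T]$, and a datum $u_*$ with $\|u_*-\psi_{1,v_0}\|_{H^1(h\mathbb Z)}\le Ch^2$, with the following properties.*

1. *Every solution of (1.1) with $\|u(0)-u_*\|\le e^{-4\pi^2/h}$ satisfies, for $0\le t\le T$,*
$$u(t)=e^{i\theta(t)}\psi_{m(t),v(t)}(\cdot-y(t))+r(t),\qquad \|r(t)\|_\infty\le Ch^2,\quad \|r(t)\|\le Ch^{1/2}.$$
2. *We have $\dot y=v$, $m(0)=1$, $v(0)=v_0$, $v(T)=v_1$, and*
$$h^{C}e^{-\Phi_h(v)}\le-\dot v\le h^{-C}e^{-\Phi_h(v)},\qquad \frac{dm}{dv}=(1+o(1))\frac h{4\pi}.$$
3. *Consequently $T=h^{O(1)}e^{\Phi_h(v_1)}$, and on $[0,T]$*
$$\sqrt{v(t)}=\sqrt{v_0}-\sqrt{\frac h{2\pi^3}}\,\log\big(1+te^{-\Phi_h(v_0)}\big)+O\big(\sqrt h\log\tfrac1h\big).$$

*The constants depend only on $v_0$ and $v_1$.*

Thus the moving soliton is orbitally unstable, and its lifetime is determined up to a power of $h$. Other initial amplitudes follow by scaling.

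The theorem has two limitations. The ball of data is exponentially small, and I do not claim that it contains the sampled function $\psi_{1,v_0}$ itself. Also, $v_1$ is arbitrarily small but fixed, so the final trapping at a lattice site is not treated.

**Method.** Section 3 shows that a frequency-truncated soliton has a nonnegative Fourier transform. This gives two-sided bounds for the emitted wave. Section 4 derives the drag law, and Section 5 constructs the nonlinear wake. Section 6 proves a linear estimate by separating slow and fast *time* frequencies. Section 7 closes the argument.

Several ideas are borrowed:

- frequency truncation, from [BF];
- the ansatz "localized part plus oscillating tail", from Beale [Be];
- flux identities in the spirit of Soffer and Weinstein [SW];
- Kato smoothing [Ka], and the virial substitution of Kowalczyk, Martel and Muñoz [KMM];
- a continuation argument of Datko [Da].

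A sign argument for the nonvanishing of a Stokes constant appears, for the Hénon map, in [GS].

## 2. Conventions and two cited facts

Put
$$\kappa=h^{-1/2},\qquad \varepsilon=e^{-\pi^2/h},\qquad \tau=\varepsilon^{-1/100}.$$
Constants in $\lesssim$ and $\asymp$ do not depend on $h$. We write $A\preceq B$, or $A=O^*(B)$, if for every $\delta>0$ we have $|A|\le\varepsilon^{-\delta}B$ for small $h$. This notation ignores all factors $e^{o(1/h)}$.

The parameter $p=(\omega,v)$ ranges over $v_1/2\le v\le2v_0$, $|m-1|\le v_0h$. We write $\psi=\psi_{m,v}$, $a=\pi/(2m)$, $N(u)=|u|^2u$, and
$$V_fw=2|f|^2w+f^2\bar w,\qquad \langle f,g\rangle=\operatorname{Re}\int f\bar g,\qquad f(x)=\int\hat f(\xi)e^{ix\xi}d\xi,\qquad \phi^\vee(\xi)=\phi(-\xi).$$
Then $\hat\psi=2^{-1/2}\operatorname{sech}(a(\xi-v/2))$.

We identify Fourier multipliers with their symbols and use two families of smooth even cutoffs with values in $[0,1]$:

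- $P_K$ equals $1$ on $|\xi|\le K$ and vanishes for $|\xi|\ge2K$;
- $\Pi_r$ equals $1$ on $|\xi|\le r-1$ and vanishes for $|\xi|\ge r$.

The traveling wave equation is $DQ=N(Q)$, where
$$D(\xi)=\omega-v\xi+E(\xi),\qquad E(\xi)=4h^{-2}\sin^2(h\xi/2).$$
In $|\xi|\le11\pi/h$ the zeros of $D$ are $\xi_j$, $j=\pm1,\dots,\pm5$, with
$$\xi_j=\frac{2\pi|j|}h+\operatorname{sgn}(j)\sqrt{\frac{2\pi|j|v}h}+O(1),\qquad D_j':=D'(\xi_j)=2\operatorname{sgn}(j)\sqrt{\frac{2\pi|j|v}h}+O(1).$$
For $\pi/h\le|\xi|\le11\pi/h$ at distance at least $1/2$ from these zeros, $|D|\gtrsim\kappa$.

Let $\xi_*=\xi_{-1}$, $\mathbb I=\{|\xi|\le\xi_*-1/2\}$ and $d(\xi)=2\pi/h-|\xi|$. On $\mathbb I$ we have $d\gtrsim\kappa$, $|\xi|\lesssim\kappa D$, $|\partial_\xi^lD|\lesssim D$, and
$$D\asymp\langle\xi\rangle^2\quad(|\xi|\le3\pi/2h),\qquad D\gtrsim_c\langle\xi_*-|\xi|\rangle\,d(\xi)\quad(|\xi|\ge c/h). \tag{2.1}$$

Let $G_0=(\omega-v\xi+\xi^2)^{-1}$, $\mathcal L_0=G_0^{-1}-V_\psi$ and $e^0=(i\psi,-\psi',\partial_\omega\psi,\partial_v\psi)$. Let $P_c$ be the projection, along the span of $e^0$, onto $\{f:\langle if,e^0_k\rangle=0\ \forall k\}$. We use two facts about the continuum equation.

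**(F1)** [We] The kernel of $\mathcal L_0$ is spanned by $i\psi$ and $\psi'$. On the range of $P_c$, $\langle\mathcal L_0f,f\rangle\asymp\|f\|_{H^1}^2$.

**(F2)** [Li] For $|t|\ge1$, $\|e^{-it\mathcal L_0}P_cf\|_\infty\lesssim|t|^{-1/2}\|f\|_{L^1}$.

Finally, for $|\alpha|<\pi/2$ and $l\ge2$, let $\mathcal S_{\alpha,l}$ be the space with norm
$$\|f\|_{\alpha,l}=\sum_{k\le l}\int e^{\alpha|\xi|}|\partial^k\hat f|\,d\xi.$$
Note that $\|fg\|_{\alpha,l}\le\|f\|_{|\alpha|,l}\|g\|_{\alpha,0}$.

## 3. The truncated soliton

### 3.1 Construction

Let $\mathcal S^\perp_{\alpha,l}$ be the subspace defined by $\langle\nu,P_1e^0_k\rangle=0$ for $k=1,2$.

**Lemma 2.** *The map $\mathcal A_0(\nu,F)=\nu-V_\psi G_0\nu-iF\cdot\nabla_p\psi$ is an isomorphism from $\mathcal S^\perp_{\alpha,l}\times\mathbb R^2$ to $\mathcal S_{\alpha,l}$. The operator $1-V_\psi G_0$ is invertible on the subspace where $\hat\nu$ is real.*

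*Proof.* Since $V_\psi G_0$ is compact, it suffices to prove injectivity. Suppose $\mathcal A_0(\nu,F)=0$. Inverting $1-V_\psi G_0(1-P_K)$ by a Neumann series, for large $K$, shows that $\nu\in\mathcal S_{0,l}$ even if $\alpha<0$.

Pair the equation with $i\psi$ and $\psi'$. This gives $F\cdot\nabla_p(4m)=F\cdot\nabla_p(2mv)=0$, because $4m$ and $2mv$ are the mass and momentum of $\psi$. Hence $F=0$ and $G_0\nu\in\ker\mathcal L_0$. Since $P_1G_0^{-1}\ge0$, the side conditions force $\nu=0$. The second claim holds because elements of the kernel have imaginary Fourier transforms. ∎

Put $G=\Pi_{\xi_*-1}/D$. Then $G\to G_0$ in operator norm, and $\|(G-G_0)N(\psi)\|_{\alpha,l}\lesssim h^2$. The implicit function theorem, applied to $\nu=N(G\nu)$, gives $Q=Q_p$ with real $\hat Q$ such that
$$Q=GN(Q),\qquad \|\partial_p^k(Q-\psi)\|_{\alpha,l}\lesssim h^2. \tag{3.1}$$
To bound the $p$-derivatives, differentiate the equation. We have $\partial_p^k(G-G_0)=O(h^2)$ on $|\xi|\le\pi/h$. Elsewhere it is polynomially bounded in $1/h$, and this is compensated by lowering $\alpha$ slightly.

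The defect $S=N(Q)-DQ=(1-\Pi_{\xi_*-1})N(Q)$ has spectrum in $|\xi|\ge\xi_*-2$. Using (3.1) with exponents close to $\pi/2$, we obtain
$$\|\partial_p^kS\|_{\alpha,l}\preceq\varepsilon^{1-2\alpha/\pi}\qquad(|\alpha|<\pi/2). \tag{3.2}$$

### 3.2 Two-sided Fourier bounds

Write $q=\hat Q$ and $n=q*q*q^\vee$, so that $q=Gn$. Put $n_*=n(\xi_*)$ and $\mathsf n(r)=e^{ar}n(r)$.

**Proposition 3.** *We have $q\ge0$, and $q\asymp e^{-a|\xi|}$ for $|\xi|\le3\pi/2h$. For $0\le r\le r'\le\xi_*$,*
$$n(-r)\asymp n(r),\qquad \langle r\rangle^2\lesssim\mathsf n(r)\lesssim\langle r\rangle^C,\qquad \mathsf n(r)\lesssim\mathsf n(r')\lesssim e^{r'-r}\mathsf n(r).$$
*For $|\xi|\ge\xi_*$, $n(\xi)\lesssim n_*e^{-(|\xi|-\xi_*)/2}$. In particular*
$$n_*^2=h^{O(1)}e^{-\Phi_h(v)}. \tag{3.3}$$

*Proof.* **Positivity.** For any fixed $K$ and small $h$, (3.1) shows that the negative part $q_-$ is supported in $|\xi|>K$. Hence
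$$\|q_-\|_1\le3\sup_{|\xi|>K}G\cdot\|q\|_1^2\|q_-\|_1.$$
For large $K$ this forces $q_-=0$.

Below, given a threshold $\Xi$, we split $q=q_{lo}+q_{hi}$ at $|\xi|=\Xi$.

**Frequencies up to $c_0/h$.** Let
$$B(\Xi)=\sup_{|\xi|\le\Xi}\frac{|q-\hat\psi|}{\langle\xi\rangle^2\hat\psi}.$$
Suppose that $K_1\le\Xi\le c_0/h$ and $\Xi^2B(\Xi)\le\delta$, with $K_1$ large and $c_0,\delta$ small.

In the equation for $q_{hi}$, the terms containing $q_{hi}$ are absorbed in $L^1$, because $G$ is small there. The remaining term is $G\,(q_{lo}*q_{lo}*q_{lo}^\vee)\lesssim e^{-a|\xi|}$. So $\|q_{hi}\|_1\lesssim e^{-a\Xi}$, and $q_{hi}$ contributes $O(e^{-a\Xi})$ to $n$. The tail of $\hat\psi$ behaves in the same way.

Now condition the density $\hat\psi\otimes\hat\psi\otimes\hat\psi^\vee$ on $\eta_1+\eta_2+\eta_3=\xi$. As $|\xi|\to\infty$, $\eta/\xi$ becomes uniformly distributed on the simplex, and the mean of $\sum\langle\eta_i\rangle^2/\langle\xi\rangle^2$ tends to $1/2$. Also $G/G_0=1+O(h^2\langle\xi\rangle^2)$. Subtracting the equations for $q$ and $\hat\psi$, and using (3.1) for bounded $\xi$, we get
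$$B\le\tfrac34B+C(h^2+\Xi^{-4}).$$
For suitable $K_1$ and $c_0$ this gives $\Xi^2B\le\delta/2$. Since $B(K_1)=O(h^2)$, continuity in $\Xi$ yields $q\asymp e^{-a|\xi|}$ for $|\xi|\le c_0/h$.

**Higher frequencies.** Suppose that $q\asymp e^{-a|\xi|}$ on $|\xi|\le\Xi$, where $c_0/h\le\Xi\le3\pi/2h$. Expand $n$ according to the number of factors $q_{hi}$.

- The term with none is $\lesssim h^{-2}e^{-a|\xi|}$. It is comparable to this for $\Xi\le|\xi|\le3\Xi/2$.
- In the terms with one, the other two factors convolve to a kernel $\lesssim\langle\eta\rangle e^{-a|\eta|}$. The kernel is comparable to this for $|\eta|\le\Xi$.
- The remaining terms are $O(e^{-3a\Xi/2})$, by (3.1).

Put $k(\eta)=\langle\eta\rangle e^{-2a\eta_-}$. For $r\ge\Xi$ we obtain
$$e^{ar}n(\pm r)\lesssim h^{-2}e^{a(r-3\Xi/2)_+}+\int_\Xi^{\xi_*}k(r-s)e^{as}\big(q(s)+q(-s)\big)ds. \tag{3.4}$$
The left side is $\gtrsim h^{-2}$ for $r\le3\Xi/2$.

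By (2.1), $k(r-s)G(\pm s)\lesssim1/d(s)$ for $\Xi\le s\le r\le\xi_*$, and $G(\pm s)\lesssim1/\kappa$ throughout. Measure both signs in the supremum norm relative to the weight
$$(hd(r))^{-M}e^{a(r-3\Xi/2)_+},\qquad \Xi\le r\le\xi_*.$$
The integral operator in (3.4) then has norm at most $C/M+C_M/\kappa$, which is below $1/2$ for a large fixed $M$. Thus $e^{ar}n(\pm r)$ is bounded by $Ch^{-2}$ times this weight. This extends $q\asymp e^{-a|\xi|}$ up to $\min(3\Xi/2,3\pi/2h)$.

After finitely many steps we reach $\Xi=3\pi/2h$, and one more step gives the polynomial upper bound. For this $\Xi$, (3.4) is a two-sided estimate on $\Xi\le r\le9\pi/4h$. Hence $n(-r)\asymp n(r)$. Since $k$ is increasing up to a constant factor, also $\mathsf n(r)\lesssim\mathsf n(r')$.

Splitting the integral at $s=r$ gives
$$\mathsf n(r')\lesssim\langle r'-r\rangle\mathsf n(r)+\kappa^{-1}\int_r^{\xi_*}k(r'-s)\mathsf n(s)\,ds.$$
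Absorbing the last term with the weight $e^{s-r}$ gives $\mathsf n(r')\lesssim e^{r'-r}\mathsf n(r)$ for $r'\le9\pi/4h$. Since $a>3/2$, this proves the tail bound up to $9\pi/4h$. Beyond that point it follows from (3.1). ∎

### 3.3 A comparison principle

Define
$$\mathsf q=\mathbf 1_{\mathbb I}\,\frac nD,\qquad \mathsf g(\xi)=\langle\xi\rangle^{1.01}(hd(\xi))^{-0.01},\qquad \mathcal V\phi=2\,\mathsf q*\mathsf q^\vee*\phi+\mathsf q*\mathsf q*\phi^\vee.$$
On $\mathbb I$, $\mathsf g\lesssim h^{-1.02}$. The function $\mathsf q-q$ is nonnegative, is $O(n_*/\kappa)$, and is supported within distance $2$ of $\pm\xi_*$. Hence for fixed $M$,
$$\mathcal V\mathsf q(\xi)\lesssim_Mn_*e^{-(|\xi|-\xi_*)/2}\qquad(|\xi|\ge\xi_*-M). \tag{3.5}$$

**Lemma 4.** *There are $K,c>0$ such that $\mathcal V(\mathsf g\mathsf q)\le(1-c)\mathsf gn$ on $\mathbb I\cap\{|\xi|\ge K\}$. Consequently, suppose that a bounded function $\nu\ge0$ satisfies $\nu\le A$ on $|\xi|\le K$ and*
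$$\nu\le(1+c)\mathcal V(\mathbf 1_{\mathbb I}\nu/D)+A\mathsf gn\quad\text{on }\mathbb I.$$
*Then $\nu\lesssim A\mathsf gn$ on $\mathbb I$.*

*Proof.* Terms containing $\mathsf q-q$ contribute $O(\mathsf gn/\kappa)$, so we may replace $\mathsf q$ by $q$. We treat $\xi>0$; the other sign is identical. Then
$$\mathcal V(\mathsf gq)/n=\mathbb E\sum_i\mathsf g(\eta_i),$$
where the expectation refers to the density $q\otimes q\otimes q^\vee$ conditioned on $\sum\eta_i=\xi$.

Put $\ell=\min(\xi,d(\xi))$, so that $\xi\lesssim\ell^2$. We have $\mathsf gq\lesssim\langle\eta\rangle^Ce^{-a|\eta|}$ and $\sum|\eta_i|=\xi+2\sum(\eta_i)_-$. So the event $\min\eta_i<-\ell^{1/4}$ contributes $O(\ell^Ce^{-\ell^{1/4}})$.

On the complementary event, $\sum\langle\eta_i\rangle=(1+o(1))\xi$ as $\ell\to\infty$. The function $\mathsf g(r)/\langle r\rangle$ is increasing, and near $\xi$ its logarithmic derivative is comparable to $1/\ell$. Hence $\sum\mathsf g(\eta_i)\le(1+o(1))\mathsf g(\xi)$. If in addition $\max\eta_i\le\xi-\delta\ell$, the factor improves to $1-c'\delta+o(1)$.

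By Proposition 3 and (2.1), the probability that $\min\eta_i\ge-\ell^{1/4}$ and $\max\eta_i>\xi-\delta\ell$ is at most
$$C\int_{\xi-\delta\ell}^{\xi+2\ell^{1/4}}\mathbf 1_{\mathbb I}(r)\,k(\xi-r)\frac{\mathsf n(r)}{\mathsf n(\xi)D(r)}\,dr\lesssim\delta+\frac1\ell.$$
Choosing $\delta$ small and then $K$ large proves the first claim. For the second, estimate $\sup_{\mathbb I}\nu/(\mathsf gn)$. ∎

**Corollary 5.** *On $\mathbb I$,*
$$|\partial_\xi^lq|\lesssim\min(\mathsf g,h^{-0.02})\,\mathsf q,\qquad|\nabla_pq|\lesssim\mathsf g\mathsf q.$$
*In the coordinates $(m,v)$, both $n|_{\mathbb I}$ and $n_*$ satisfy*
$$|\partial_m\log n|\lesssim h^{-1.02},\qquad|\partial_v\log n|\lesssim h^{-0.52}. \tag{3.6}$$
*Moreover $\|S\|_{0,l}\lesssim h^{-0.02}n_*$ and $\|S'\|_{0,l}+\|\nabla_pS\|_{0,l}\lesssim h^{-1.04}n_*$.*

*Proof.* Differentiate $n=q*q*q^\vee$ and $q=Gn$. Lemma 4 and induction give $|\partial_\xi^ln|\lesssim\mathsf gn$ for every $l$. Interpolation on unit intervals, where $n$ is comparable to a constant, improves this to $|\partial_\xi^ln|\lesssim\mathsf g^{1/100}n$. Lemma 4 also gives $|\partial_mn|\lesssim\mathsf gn$.

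The map $q\mapsto q*q*q^\vee$ commutes with translations, so $\mathcal D=\partial_v+\frac12\partial_\xi$ acts on it as a derivation. Since $\mathcal DD=\frac12E'-\xi$ and $\nabla_p\xi_*=O(\kappa)$, we have $|\mathcal DG|\lesssim h^{1/2}\mathsf g/D$. Since $\mathcal D\hat\psi=0$, we have $\mathcal Dn=O(h^2)$ for bounded $\xi$. Lemma 4 gives $|\mathcal Dn|\lesssim h^{1/2}\mathsf gn$, which proves (3.6).

The bounds on $S$ follow from (3.5), with the $\xi$-derivatives and the $p$-derivative placed on different factors. ∎

## 4. The near field and the drag law

Let $G_+=\Pi_{11\pi/h}(D-i0)^{-1}$ and $H_\pm(x)=\pi^{-1/2}\int_{-\infty}^{\pm x}e^{-s^2}ds$. Subtracting the poles gives
$$R_0:=G_+\nu=\phi+\sum_\pm H_\pm r_0^\pm,\qquad r_0^\pm=\sum_{\pm j>0}a_je^{i\xi_jx},\qquad a_j=\frac{2\pi i\,\hat\nu(\xi_j)}{|D_j'|},$$
with $\|\phi\|_{\alpha,l}\le h^{-C}\|\nu\|_{\alpha,l+2}$.

Given functions $\nu(p)$ and $F(p)\in\mathbb R^2$, let $r_1^\pm$ be the exponential polynomial solving
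$$Dr_1^\pm=iF\cdot\nabla_pr_0^\pm+N(r_0^\pm). \tag{4.1}$$
We use only the frequencies present on the right, and we require the coefficient of each $e^{i\xi_jx}$, a quadratic polynomial, to vanish at $0$.

No small divisors occur. Indeed,
$$E(k-k'+k'')-E(k)+E(k')-E(k'')=\frac8{h^2}\cos\frac{h(k+k'')}2\,\sin\frac{h(k-k')}2\,\sin\frac{h(k''-k')}2, \tag{4.2}$$
so $|D(\xi_j-\xi_k+\xi_l)|\gtrsim\kappa^2$ when $k\ne j,l$. Set
$$R=R_0+\sum_\pm H_\pm r_1^\pm,\qquad\gamma(p)=\kappa\,n_*^2.$$

**Proposition 6.** *There are smooth $\nu(p)$ and $F(p)$ with the following properties.*

*(a) Together with any fixed number of $p$-derivatives,*
$$\|\nu\|_{\alpha,l}\preceq\varepsilon^{1-2\alpha/\pi}\quad(|\alpha|<\pi/2),\qquad|a_j|\preceq\varepsilon^{|j|},\qquad|F|\preceq\varepsilon^2.$$
*Also $\|R_0\|_\infty\lesssim h^{-0.02}n_*$ and $|a_j|\lesssim n_*/\kappa$.*

*(b) The residual $\mathcal E=(iF\cdot\nabla_p-D)(Q+R)+N(Q+R)$ is $O^*(\varepsilon^5\tau^3)$ on $|x|\le10\tau$.*

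*(c) Along $\dot p=F(p)$,*
$$\dot v=-(1+o(1))\frac{2\pi^3n_*^2}{\sqrt{2\pi vh}}\asymp-\gamma,\qquad\frac{dm}{dv}=(1+o(1))\frac h{4\pi},\qquad\Big|\nabla_p\frac{dm}{dv}\Big|\lesssim1.$$

*Proof.* **Iteration.** Near each zero, $1/D$ is $O(\kappa^{-1})$ times a simple pole. Therefore $V_Q(G_+-G_0)=O(\kappa^{-1})$ on $\mathcal S_{\alpha,l}$. By Lemma 2,
$$\mathcal A(\nu,F)=\nu-V_QG_+\nu-iF\cdot\nabla_pQ$$
is uniformly invertible. Each $p$-derivative of $\mathcal A^{-1}$ costs a power of $h$ and finitely many $\xi$-derivatives.

A direct expansion gives
$$\mathcal E=S+\mathcal B(\nu,F)-\mathcal A(\nu,F)+(1-\Pi_{11\pi/h})\nu+iF\cdot\nabla_p(R-R_0)+N(R)-N(R_0),$$
where
$$\mathcal B=\big[N(Q+R)-N(Q)-V_QR_0-N(R)\big]+\big[iF\cdot\nabla_pR_0+N(R_0)-D(R-R_0)\big].$$
Every term of the first bracket contains $Q$. By (4.1), every term of the second contains $\phi$, $\nabla_p\phi$, or an entire function with Gaussian decay in strips. Thus for $\alpha\ge0$, $\mathcal B$ is a polynomial in $(\nu,\nabla_p\nu,F)$ with values in $\mathcal S_{\alpha,l}$. It has no constant or linear term, and it loses only a power of $h$ and finitely many $\xi$-derivatives.

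Starting from zero, iterate $(\nu,F)\mapsto\mathcal A^{-1}(S+\mathcal B(\nu,F))$ five times. By (3.2), every iterate obeys the bound on $\nu$ in (a). For $\alpha<0$ this uses $\|\mathcal B\|_{0,l}\preceq\varepsilon^2$. In $\mathcal S_{0,l}$, successive differences gain a factor $O^*(\varepsilon)$, so at the end $S+\mathcal B-\mathcal A=O^*(\varepsilon^6)$. Letting $\alpha\to\pi/2$ gives $|a_j|\preceq\varepsilon^{|j|}$ and $(1-\Pi_{11\pi/h})\nu=O^*(\varepsilon^{5.5})$.

**Fluxes.** The function $U_0=Q+R_0$ satisfies, in $\mathcal S_{0,l}$,
$$DU_0=N(U_0)-N(R_0)+iF\cdot\nabla_pQ+O^*(\varepsilon|F|+\varepsilon^3).$$
Pair this with $iU_0$ and with $U_0'$. By gauge and translation invariance, the nonlinear terms reduce to $-\langle N(R_0),iQ\rangle$ and $-\langle N(R_0),Q'\rangle$. Both are $O^*(\varepsilon^3)$.

The left side is computed by Plemelj's formula, since $U_0=(D-i0)^{-1}DU_0$. With $M=\int|Q|^2$, $P=\langle-iQ',Q\rangle$ and $\Gamma_j=|D_j'||a_j|^2$, we get
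$$F\cdot\nabla_pM=-\sum_j\Gamma_j+O^*(\varepsilon^3),\qquad F\cdot\nabla_pP=-\sum_j\xi_j\Gamma_j+O^*(\varepsilon^3). \tag{4.3}$$
At first the errors are $O^*(\varepsilon|F|+\varepsilon^3)$. But $(M,P)=(4m,2mv)+O(h^2)$ in $C^k$, so $F=O^*(\varepsilon^2)$, and (4.3) follows. The same argument applies to $p$-derivatives. Statement (b) now follows from the formula for $\mathcal E$.

**The leading amplitude.** The source $S$ satisfies the side conditions, so the first iterate is $(S,0)+\mathcal A^{-1}V_QG_+S$. Because $S$ has only high frequencies, Corollary 5 gives
$$\|\nu-S\|_{0,l}\lesssim\kappa^{-1}h^{-0.02}n_*.$$
Hence $\hat\nu(\xi_{-1})=(1+o(1))n_*$ and $\hat\nu(\xi_1)=o(n_*)$. This completes (a), and with (4.3) it gives the first two claims of (c).

The first $p$-derivative of $\mathcal A$ is $O(1)$, with a loss of $\xi$-derivatives. So Corollary 5 also gives $|\nabla_p[\hat\nu(\xi_{\pm1})]|\lesssim h^{-1.1}n_*$. By (4.3),
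$$\frac{dM}{dP}=\Big(\xi_{-1}+(\xi_1-\xi_{-1})\frac{\Gamma_1}{\Gamma_1+\Gamma_{-1}}\Big)^{-1}+O^*(\varepsilon).$$
Its gradient is $O(h^2\kappa h^{-1.1})=O(1)$, which proves the last claim. ∎

## 5. The wake

### 5.1 Trajectories

Fix a smooth increasing function $\Theta$ that equals $0$ on $(-\infty,1]$ and $1$ on $[2,\infty)$. Let $p_0$ correspond to $(m,v)=(1,v_0)$, and put $T_*=h^{10}/\gamma(p_0)$. The *reference trajectory* $\sigma^0=(\theta^0,y^0,p^0)$ is defined by
$$\dot\theta^0=\omega^0,\qquad\dot y^0=v^0,\qquad\dot p^0=\Theta(4+t/T_*)F(p^0),\qquad\sigma^0(0)=(0,0,p_0).$$
Let $T$ be the time at which $v^0=v_1$.

Proposition 6(c) and (3.3) give part 2 of Theorem 1 for this trajectory. Integrating gives
$$1+te^{-\Phi_h(v_0)}=h^{O(1)}e^{\Phi_h(v^0(t))-\Phi_h(v_0)},$$
which is part 3. In particular $T\preceq\varepsilon^{-2}$.

Write $\gamma(t)=\gamma(p^0(t))$, so that $\int_0^T\gamma\lesssim1$. By (3.6), $|\frac d{dt}\gamma^{-1}|\lesssim h^{-0.52}$. Hence
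$$\big(\gamma(s)^{-1}+t-s\big)^{-1}\lesssim h^{-0.52}\gamma(t)\qquad(s\le t). \tag{5.1}$$

Call $\sigma=(\theta,y,p)$ *admissible* up to time $t_*\le T$ if $\sigma=\sigma^0$ for $t\le\tau$ and, on $[0,t_*]$,
$$\dot\sigma=(\omega,v,F(p))+\beta,\qquad\|\beta^{(l)}\|_{L^2(0,t_*)}\le\varepsilon^{13/4}\tau^{-l}\quad(0\le l\le10^4). \tag{5.2}$$
Admissibility implies
$$|p-p^0|\preceq\|\beta\|_{L^1}\preceq\varepsilon^{9/4},\qquad|\theta-\theta^0|+|y-y^0|\preceq\varepsilon^{1/4}. \tag{5.3}$$
To see this, use as coordinates the value of $m$ at which an orbit of $F$ meets $v=v_0$, and the flow time from that point. By Proposition 6 their gradients are $O(1)$ and $O^*(\varepsilon^{-2})$. The derivatives of $p$ with respect to them are $O^*(1)$ and $O^*(\varepsilon^2)$.

Put
$$\eta(s)=\varepsilon^4+\sum_{l<10^4}\tau^l\sup_{|s'-s|\le\tau,\ s'\le t_*}|\beta^{(l)}(s')|.$$
Sobolev's inequality gives $\sup\eta\preceq\varepsilon^{13/4}$ and $\|\eta\|_{L^2(-3T_*,t_*)}\preceq\varepsilon^3$. The same bounds hold for local suprema of $\eta$, so the lattice sums below can be estimated by integrals.

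Finally, for a function $\Phi$ on $\mathbb R$ define
$$\mathcal T\Phi=e^{i\theta}\Phi(\cdot-y)|_{h\mathbb Z},\qquad\text{and let}\qquad e=(iQ,-Q',\partial_\omega Q,\partial_vQ).$$

**Proposition 7.** *To each admissible $\sigma$ corresponds a lattice function $U(t)$, depending only on the past of $\sigma$, such that*
$$(i\partial_t+\Delta_h)U+N(U)=i\mathcal T(\beta\cdot e)+\mathcal E_U,\qquad\|\mathcal E_U\|_{L^2_tL^2_x}\preceq\tau^5\varepsilon^4.$$
*It equals $\mathcal T(Q+R)$ for $|x-y^0|\le\tau$, and*
$$\|U-\mathcal TQ\|_\infty^2\lesssim\gamma(t),\qquad\|U-\mathcal TQ\|^2\lesssim h,\qquad\|(U-\mathcal TQ)(0)\|^2\lesssim h^{11}.$$

The rest of this section is the proof. We construct the wake to the right of the soliton, where $j=1,\dots,5$. The left side is identical, with directions reversed.

### 5.2 Phases

From each point $(s,y^0(s))$ emit a straight ray with frequency $k_j=\xi_j(p^0(s))$ and velocity $\mathsf v_j=E'(k_j)\asymp\kappa$:
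$$x=y^0(s)+(t-s)\mathsf v_j(s).$$
Since $\dot\xi_j=(\dot v\,\xi_j-\dot\omega)/D_j'$, we have $-\dot{\mathsf v}_j\asymp\kappa|\dot v^0|$. So earlier rays are faster, and rays never cross. The Jacobian is
$$J_j=|\partial_sx|\asymp\kappa\big(1+(t-s)|\dot v^0(s)|\big).$$
The emission time $s_j(t,x)$ is therefore defined for $x\ge y^0(t)-1$. The phase
$$S_j=\theta^0(s)+k_j\,(x-y^0(s))-E(k_j)(t-s),\qquad s=s_j(t,x),$$
satisfies $\partial_xS_j=k_j$ and $\partial_tS_j=-E(k_j)$. Rescaling $t$ and $x$ by $\varepsilon^2$, and using (5.1), we obtain
$$|\partial_{t,x}^lk_j|\preceq\varepsilon^{2l},\qquad|\partial_{t,x}^ls_j|\preceq\varepsilon^{2l-2},\qquad|\partial_xk_j|\lesssim h^{-0.52}\gamma(t). \tag{5.4}$$

Different families have separated frequencies at each point. Suppose that rays $j\ne k$, emitted at times $s\le s'$ in $[-3T_*,T]$, meet, and let $\delta=|\mathsf v_j(s)-\mathsf v_k(s')|$. The ray equations give $s'-s\preceq\varepsilon^{-2}\delta$. Hence
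$$\kappa\lesssim|\mathsf v_j(s')-\mathsf v_k(s')|\preceq\delta.$$
So for $k\ne j,l$, the divisor $\mathsf D_{jkl}$ given by (4.2) at $(k_j,k_k,k_l)$ satisfies $1/\mathsf D_{jkl}=O^*(1)$.

### 5.3 Amplitudes

Define $A_j$ by
$$\big(\partial_t+\mathsf v_j\partial_x+\tfrac12\partial_x\mathsf v_j\big)A_j=i\lambda_jA_j,\qquad A_je^{iS_j}\big|_{x=y(t)}=\Theta(3+t/T_*)\,e^{i\theta}a_j(p). \tag{5.5}$$
Here $\lambda_1=|A_1^0|^2$ and $\lambda_j=2|A_1^0|^2$ for $j\ge2$, where $A_1^0$ is the amplitude belonging to $\sigma^0$. This is not circular, because $|A_j|^2J_j$ is constant along rays whatever $\lambda_j$ is.

The deviation $\mathsf x=(p-p^0,\varepsilon^2(y-y^0))$ satisfies $|\mathsf x|\preceq\varepsilon^{9/4}$, and $|\partial_t^l\mathsf x|\preceq\tau^{1-l}\eta$ for $l\ge1$. The boundary phase $\theta-S_j(t,y)$ has time derivative $D_p(k_j(t,y))+O(|\beta|/h)$, and the first term vanishes when $\mathsf x=0$. Integrating along rays gives
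$$|A_j|\preceq\varepsilon^j,\qquad|\partial_{t,x}A_j|\preceq\varepsilon^{j+2},\qquad|\partial_{t,x}^lA_j|\preceq\varepsilon^j\tau^{2-l}\eta(s_j)\quad(2\le l\le5000). \tag{5.6}$$
It also gives $|A_1|^2-|A_1^0|^2=O^*(\varepsilon^4)$.

Conservation of $|A_j|^2J_j$, together with (5.1) and (4.3), yields
$$|A_j|^2\lesssim h^{0.98}\gamma(t),\qquad\int|A_j|^2dx\lesssim h\int_{-2T_*}^t\gamma(s)\,ds. \tag{5.7}$$

We have $e^{-iS_j}(i\partial_t+\Delta_h)e^{iS_j}=i\partial_t+\mathcal H_{k_j}$, where
$$\mathcal H_kA(x)=h^{-2}\sum_\pm\Big[e^{i\int_x^{x\pm h}k}A(x\pm h)-e^{\pm ihk(x)}A(x)\Big].$$
This operator is symmetric for every real function $k$. Its first-order Taylor expansion is $iE'(k)\partial_x+\frac i2E''(k)k_x$.

The coefficient of $e^{iS_j}$ in the residual of $\sum A_je^{iS_j}$ is
$$\mathcal E_j=(i\partial_t+\mathcal H_{k_j})A_j+\Big(2\sum_l|A_l|^2-|A_j|^2\Big)A_j.$$
By (5.4)–(5.6),
$$|\partial_x^l\mathcal E_j|\preceq\varepsilon^j\tau^{-l}\eta(s_j),\qquad\|\partial_x^l\mathcal E_j\|_{L^2_x}\preceq\varepsilon^{j+3}\tau^{-l}\qquad(l\le4900).$$
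Only $\mathcal E_1$ is too large to neglect.

### 5.4 An outgoing corrector

Write $X^0=x-y^0(t)$. Extend $k_1$ and $A_1$ to the whole line by
$$\tilde k=\xi_1(p^0)+\Theta(4X^0/\tau)\big(k_1-\xi_1(p^0)\big),\qquad\tilde A=\Theta(4X^0/\tau)A_1.$$
Let $\rho$ solve, on $\mathbb R$,
$$(i\partial_t+\mathcal H_{\tilde k}+V_{\tilde A})\rho=-\Theta(X^0/4\tau)\,\mathcal E_1,\qquad\rho(0)=0.$$
We claim that
$$\|\partial_x^l\rho\|_{L^2}\preceq\varepsilon^2\tau^{-l/2}\quad(l\le4001),\qquad\sup_{X^0\le3\tau}|\rho|\preceq\varepsilon^6. \tag{5.8}$$

Write $\mathcal H_{\tilde k}=\sum_\pm\alpha_\pm\nabla_\pm+\alpha_0$, where $\nabla_\pm A=(A(\cdot\pm h)-A)/h$. Then $|\partial_x\alpha_\pm|\lesssim\|\partial_x\tilde k\|_\infty$. For $l\ge1$, the quantities $\partial^{l+1}\alpha_\pm$, $\partial^l\alpha_0$ and $\partial^lV_{\tilde A}$ are $O^*(\varepsilon^2\tau^{-l})$.

So in the energy estimate for the family $\tau^{l/2}\partial^l\rho$, all coefficients are $O(h^{-0.52}\gamma(t))$. Their time integral is $o(1/h)$. Gronwall's inequality gives the first bound in (5.8).

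For the second bound, put $\rho_l=\tau^{l/4}\partial^l\rho$ and $\mathsf m=(1+e^{X^0-3\tau})^{-1}$. Differentiate $\sum_{l\le4000}\int\mathsf m|\rho_l|^2$ in time. The mass current of $\mathcal H_{\tilde k}$ is
$$\frac2h\operatorname{Im}\Big(\bar\rho_l(x)e^{i\int_x^{x+h}\tilde k}\rho_l(x+h)\Big)\ge c\kappa|\rho_l|^2-C|\rho_l||\nabla_+\rho_l|.$$
Since $\mathsf m$ is decreasing, the terms involving derivatives of $\mathsf m$ are at most
$$\int|\mathsf m'|\big(-c\kappa|\rho_l|^2+C|\rho_{l+1}|^2\big).$$
After summation over $l$, only $\|\rho_{4001}\|^2\preceq\varepsilon^{20}$ remains. On the support of the source, $\mathsf m\le e^{-\tau}$. Gronwall's and Sobolev's inequalities now give the second bound.

Set
$$U^{far}=\sum_jA_je^{iS_j}+\rho e^{iS_1}+\sum_{k\ne j,l}\frac{A_j\bar A_kA_l}{\mathsf D_{jkl}}e^{i(S_j-S_k+S_l)}.$$
The last sum is $O^*(\varepsilon^4)$. It cancels the nonresonant cubic terms up to $O^*(\varepsilon^6)$, on a set of length $O^*(\varepsilon^{-2})$. The uncancelled terms containing $\rho$ are $O^*(\varepsilon^3|\rho|+\varepsilon|\rho|^2)$.

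Thus on $X^0\ge\tau$ the residual of $U^{far}$ has two parts. One is $O^*(\varepsilon^5)$ in $L^2_x$. The other is $O^*(\varepsilon\eta(t))$ pointwise and is supported in $X^0\le8\tau$.

### 5.5 Matching

Let $X=x-y(t)\in[\tau/2,5\tau/2]$. At $x=y(t)$ we have
$$\partial_xk_j=-F\cdot\nabla_p\xi_j/D_j'+O^*(\varepsilon^4),\qquad D(k_j)=D_j'(k_j-\xi_j)+O^*(\varepsilon^4).$$
Differentiate the boundary condition in (5.5) in time, and use the transport equation to find $\partial_xA_j$ there. Taylor's formula then gives
$$A_je^{iS_j}=e^{i\theta+i\xi_jX}\big(a_j+\mathsf p_j(X)\big)+O^*(\tau^4\varepsilon\eta),$$
where
$$\mathsf p_j(X)=\frac{-F\cdot\nabla_pa_j-\frac12D''(\xi_j)(\partial_xk_j)a_j+i\lambda_ja_j}{D_j'}\,X+\frac i2(\partial_xk_j)a_jX^2.$$
Up to the same error, this polynomial satisfies
$$-iD_j'\mathsf p_j'-\tfrac12D''(\xi_j)\mathsf p_j''=iF\cdot\nabla_pa_j-(F\cdot\nabla_p\xi_j)a_jX+\lambda_ja_j.$$
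This is the $e^{i\xi_jX}$ component of (4.1), up to $O^*(\varepsilon^5)$.

The nonresonant components agree up to $O^*(\varepsilon^6\tau^2)$. The functions $Q$, $\phi$, $1-H_+$, $H_-$ and $\rho$ are $O^*(\varepsilon^6)$ in this region. Hence
$$U^{far}-e^{i\theta}(Q+R)(X)=O^*(\tau^4\varepsilon\eta).$$

On the lattice, define
$$U=\big(1-\Theta(|X^0|/\tau)\big)\mathcal T(Q+R)+\Theta(|X^0|/\tau)\,U^{far}.$$
Since $\|\Delta_h\|\le4h^{-2}$, the gluing error is controlled by the last estimate. The residual of the inner piece is $\mathcal T\mathcal E+i\mathcal T(\beta\cdot e)+O^*(\tau\varepsilon|\beta|)$. Summing all errors and using $\|\eta\|_{L^2}\preceq\varepsilon^3$ gives the bound on $\mathcal E_U$. The size bounds follow from (5.7) and Proposition 6(a). This proves Proposition 7. ∎

## 6. The linear estimate

### 6.1 Statement

Let $V=V_{Q+R_0}-V_{R_0}=V_Q+V_1$. We use the same letter for this potential transported to the lattice by $\mathcal T$. For an admissible trajectory, consider
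$$(i\partial_t+\Delta_h+V)w=-i\mathcal T(\beta\cdot e)+f. \tag{6.1}$$
In this section the forcing $\beta(t)\in\mathbb R^4$ in (6.1) is arbitrary.

In the symbol $D$ we now replace $(\omega,v)$ by $(\dot\theta,\dot y)$. At frequencies $O(1/h)$ this is a change of size $O^*(\varepsilon^3)$. With $\mathcal L=D-V$ we then have
$$(i\partial_t+\Delta_h+V)\mathcal T=\mathcal T(i\partial_t-\mathcal L).$$

For functions of space and time, $\|\cdot\|$ denotes the $L^2_tL^2_x$ norm. The norms $\|\cdot\|_\pm$ carry the weights $\langle X\rangle^{\pm2}$, where $X=x-y(t)$. Put $\varsigma=h^{-1.1}n_*$. By Proposition 6(a), $\|V_1\Phi\|_+\lesssim\varsigma\|\Phi\|_-$.

The matrix $\Omega_{lk}=\langle ie_l,e_k\rangle$ is uniformly invertible. Define $c(t)\in\mathbb R^4$ by
$$\langle iw,\mathcal Te_k\rangle=\sum_lc_l\Omega_{lk}.$$
Let $J$ be the matrix with $Jc=(c_3,c_4,0,0)$. Differentiating $DQ-N(Q)=-S$ shows that $\mathcal Le_k-i\sum_le_lJ_{lk}$ is a combination of $iS$, $S'$, $\nabla_pS$ and $V_1e_k$, up to $O^*(\varepsilon^3)$. The symmetry of $D-V_Q$ gives $\Omega J+J^T\Omega=O^*(\varepsilon^2)$.

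Differentiate the definition of $c$, and use Poisson summation to compare lattice and continuum pairings. We obtain
$$b:=\dot c-Jc+\beta=\langle w,\mathcal T\mathsf r\rangle+O(\|f(t)\|)+O^*\big(\varepsilon^2\|w(t)\|+\varepsilon|\beta|\big). \tag{6.2}$$
Here $\mathsf r(p)$ is a vector of such combinations, with spectrum in $|\xi|\le16\pi/h$. By Corollary 5, (3.2) and Proposition 6,
$$\|\mathsf r\|_{0,l}\lesssim\varsigma,\qquad\|\mathsf r\|_{-\alpha,l}+\|\nabla_p\mathsf r\|_{-\alpha,l}\preceq\varepsilon^{1+2\alpha/\pi}\quad(0\le\alpha<\pi/2). \tag{6.3}$$

A *window* is an interval $I=[t_0,t_1]$ of length at most $1/\mu_0$, where $\gamma=\gamma(t_0)$ and $\mu_0=h^{-3/4}\gamma$.

**Proposition 8.** *Let $w$ solve (6.1) on a window $I$. Put $\bar c=\sup_I|c|$ and, with all norms taken over $I$,*
$$\mathcal D_I=\|w(t_0)\|+\|f\|_{L^1L^2}+\|f\|+\|\beta\|_{L^2}+h^{-1}\bar c+(\bar c\,\|\beta\|_{L^1})^{1/2}.$$
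*Then $\sup_I\|w(t)\|\lesssim\mathcal D_I$.*

*Moreover, let $\mathcal K$ be supported in $[0,2\tau]$, with $\|\mathcal K^{(l)}\|_{L^1}\lesssim_l\tau^{-l}$ for all $l$. Then*
$$\|\mathcal K*\langle w,\mathcal T\mathsf r\rangle\|_{L^2(t_0+2\tau,t_1)}\preceq\varepsilon\,\mathcal D_I. \tag{6.4}$$

### 6.2 Preliminaries

Extend the trajectory from $I$ to $\mathbb R$ by switching off $\dot p$, $\dot\theta-\omega$ and $\dot y-v$ over a time $1/h$. Then $|\dot p|\lesssim\gamma$ and $|\ddot p|\lesssim h\gamma$.

On the whole line, $v$ varies by $O(h^{3/4})$ and $m$ by $O(h^{7/4})$. Freeze $\xi_*$, $\mathbb I$, $n$, $\mathsf q$ and $\mathsf g$ at time $t_0$. By (3.6), at all times,
$$q_{p(t)}\le(1+o(1))\mathsf q,\qquad D_{p(t)}=(1+o(1))D_{p(t_0)}\ \text{ on }\mathbb I. \tag{6.5}$$

Fix a constant $\mu_1$ much larger than $\|V\|_\infty$. For $\mu_0\le\mu\le\mu_1$ put
$$\mathcal N(z)=\sup_t\|z(t)\|+\mu^{1/2}\|z\|,\qquad\|f\|_*=\inf_{f=f_1+f_2}\big(\|f_1\|_{L^1L^2}+\|f_1\|+\mu^{-1/2}\|f_2\|\big).$$

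Let $\mathcal I=P_{20\pi/h}\mathcal T^*$. This operator is bounded in all these norms, and so is $\mathcal T$ on functions with spectrum in $|\xi|\lesssim1/h$. Poisson summation gives
$$\mathcal T^*\mathcal T\Phi=\sum_ke^{2\pi ik(X+y)/h}\Phi.$$
We call the terms with $k\ne0$ *aliases*. Finally, let $\chi_1$, $\chi$ and $\tilde\chi$ be the cutoffs $P_{\Lambda/2}$, $P_\Lambda$ and $P_{2\Lambda}$ acting in the *time* variable.

**Lemma 9 (local smoothing).** *There are fixed constants $K$ and $\Lambda$ with the following property. If $\mathcal N(z)<\infty$ and $(i\partial_t+i\mu+\Delta_h+V)z=g+f$ on $\mathbb R$, then*
$$\mathcal N(z)+\|z\|_-\lesssim\|g\|_++\|f\|_*+\|\chi_1P_K\mathcal Iz\|_-.$$

*Proof.* We may replace $V$ by $V_\Psi$, where $\Psi=\mathcal T\psi_{1,v}$, at the cost of a term $O(h)\|z\|_-$ in $\|g\|_+$. The mass identity gives
$$\mathcal N(z)\lesssim\|z\|_-+\|g\|_++\|f\|_*.$$
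Write $z=z_0+z_\pi+z_m$. Here $z_0$ and $z_\pi=P^\pi z$ are cut off at scale $K$ around the lattice frequencies $0$ and $\pi/h$, and $z_m=P^mz$ is the rest.

**Middle frequencies.** On the support of $P^m$ we have $|E'|\ge K$. Two integrations by parts in $\xi$ give
$$\big\|\langle x-y(t)\rangle^{-2}e^{i(t-s)\Delta_h}P^m\langle x-y(s)\rangle^{-2}\big\|\lesssim\langle K(t-s)\rangle^{-2}.$$
Use Duhamel's formula, and a $TT^*$ argument for the source $f$. This gives
$$\|z_m\|_-\lesssim K^{-1}\|z\|_-+\|g\|_++\|f\|_*.$$

**Frequencies near $0$.** We have $z_0=\mathcal TP_K\mathcal Iz$. The equation bounds the time derivative of $P_K\mathcal Iz$, so
$$\|(1-\chi_1)P_K\mathcal Iz\|_-\le C_K\Lambda^{-1}\big(\|z\|_-+\|g\|_++\|f\|_*\big).$$

**Frequencies near $\pi/h$.** Here the potential acts repulsively. First put
$$z'=z_\pi-\tfrac{h^2}8P^\pi(\Psi^2\bar z_\pi).$$
Since $\Delta_h=-4h^{-2}+O(K^2)$ on this band, the substitution removes the term $P^\pi(\Psi^2\bar z_\pi)$ from the equation, up to localized errors of relative size $O_K(h^2)$.

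Define $\xi_0(t)=O(1)$ by $E'(\xi_0)=\dot y$. Write
$$\overline{z'}=e^{i\vartheta(t)+i(\pi/h+\xi_0)X}B(t,X),$$
where $B$ has spectrum in $|\xi|\le3K$. For a suitable real phase $\vartheta$,
$$(i\partial_t+i\mu)B=\big(-\partial^2+\partial\,\mathsf e\,\partial+4\operatorname{sech}^2X+\dot\xi_0X\big)B+g_B+f_B.$$
The multiplier $\mathsf e$ is $O_K(h^2)$ in $C_c^\infty$. Commuting $P^\pi$ with the potential, and using the bound on $z_m$, we get
$$\|g_B\|_+\lesssim K^{-1}\|z\|_-+\|g\|_++\|f\|_*,\qquad\|f_B\|_*\lesssim\|f\|_*.$$

Differentiate $2\operatorname{Im}\int\arctan(X)\,\bar BB'$ in time. In terms of $\phi=B/\langle X\rangle$, the main term is
$$\int4|\phi'|^2+\Big(\frac{2(X^2-1)}{(1+X^2)^2}+16(1+X^2)\arctan X\,\tanh X\operatorname{sech}^2X\Big)|\phi|^2\,dX.$$
On each half-line the negative part of the first weight has integral $1$. The second weight is nonnegative, and it is at least $3$ on $[1/2,1]$. Furthermore
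$$\sup_{[0,1]}|\phi|^2\le2.8\int_{1/2}^1|\phi|^2+3.5\int_0^1|\phi'|^2.$$
So the time integral of the main term controls $\mathsf B^2:=\|\langle X\rangle^{-1}B'\|^2+\|B\|_-^2$.

The term $\partial\mathsf e\partial$ contributes $O_K(h^2)\mathsf B^2$. The term $\dot\xi_0X$ enters only through commutators of size $O(\gamma)=o(\mu)$. Combine the virial identity with the energy identities for $B$ and $B'$. Up to terms $C_K\|f\|_*\mathcal N(z)$, they read
$$\mathsf B^2\lesssim\|g_B\|_+\mathsf B+\mu\|B\|(\|B\|+\|B'\|),\qquad\mu\|B\|^2\lesssim\|g_B\|_+\mathsf B,\qquad\mu\|B'\|^2\lesssim K\|g_B\|_+\mathsf B+\mathsf B^2.$$
Using $\|B\|\|B'\|\le K^{1/2}\|B\|^2+K^{-1/2}\|B'\|^2$, we get
$$\mathsf B\lesssim K^{1/2}\|g_B\|_++C_K\big(\|f\|_*\mathcal N(z)\big)^{1/2}.$$

Add the three estimates. The total coefficient of $\|z\|_-$ on the right is $O(K^{-1/2})+C_K/\Lambda+o(1)$. It is absorbed by choosing first $K$ and then $\Lambda$ large. ∎

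### 6.3 Proof of Proposition 8

**Step 0: extension.** For $t>t_1$, continue (6.1) with $f=0$. Choose $\beta$ there so that $c(t)=c(t_1)(t_1+1-t)_+$; by (6.2) this is a solvable linear condition. On $[t_0-1,t_0]$, solve backwards with $f=0$ and $c$ constant, and multiply by $t-t_0+1$. Before that time set $w=0$.

Multiply $w$, $f$, $\beta$ and $c$ by $e^{-\mu(t-t_0)}$, keeping their names. Write $\mathcal N=\mathcal N(w)$, and assume for now that $\mathcal N<\infty$. Put
$$W=\mathcal Iw,\qquad Y=\chi W,\qquad Y_{lo}=P_{K'}Y,\qquad Y_{out}=(1-\Pi_{\xi_*-1})Y,\qquad\Pi=\Pi_{\xi_*-M},$$
where $K'$ and $M$ are large constants chosen in Step 2. Define
$$\mathcal R=\varsigma\|Y_{lo}\|_-+\|f\|_*+\|\beta\|_{L^2}+h^{1/4}\mathcal N.$$

At spatial frequencies in $\mathbb I$,
$$(i\partial_t+i\mu-\mathcal L)Y=\mathfrak b+\mathfrak f,\qquad\mathfrak b=-i\chi\mathcal I\mathcal T(\beta\cdot e),\qquad\mathfrak f=\mathbf 1_{\mathbb I}\big(\chi\mathcal If+[\chi,\mathcal L]W\big). \tag{6.6}$$
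We claim that $\|\mathfrak b\|_++\|\mathfrak f\|_*\lesssim\mathcal R$. Only the term $\xi[\chi,\dot y]W$ needs comment. By Taylor's formula, $[\chi,\dot y]=O(\gamma)$ and $[\chi,\dot y](1-\tilde\chi)=O(h\gamma)$. The equation for $W$ gives
$$\|\xi\mathbf 1_{\mathbb I}\tilde\chi W\|\lesssim\kappa\|D\mathbf 1_{\mathbb I}\tilde\chi W\|\lesssim\kappa\big(\|w\|+\|f\|+\|\beta\|_{L^2}\big).$$
Since $\kappa\gamma\le h^{1/4}\mu$, the claim follows.

**Step 1: elliptic estimate.** The operator
$$\mathcal G=(\Pi_{\xi_*-1}-P_{K'})(D-i\mu-i\partial_t\tilde\chi)^{-1}$$
is a multiplier in $\xi$ whose values are operators on $L^2_t$. By (6.5) its norm at $\xi$ is at most $(1+o(1)+C\Lambda/K'^2)/D(\xi)$.

Define $Y_m$ by the convergent Neumann series for $Y_m=\mathcal GV_Q(Y_{lo}+Y_m)$. Put
$$Y^\flat=Y_{lo}+Y_m,\qquad Y^\sharp=Y-Y^\flat.$$
From (6.6),
$$\|Y^\sharp-Y_{out}\|\le CK'^{-2}\|Y_{out}\|_-+C\mathcal R. \tag{6.7}$$

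Apply Lemma 4 to $\nu(\xi)=\|\widehat{V_QY^\flat}(\cdot,\xi)\|_{L^2_t}$. By Corollary 5, the contribution of $Y_{lo}$ is $\lesssim\mathcal V(\mathsf g\mathsf q)\|Y_{lo}\|_-$. For large $K'$, (6.5) shows that the contribution of $Y_m$ has the form required by the lemma. Therefore
$$\|\hat Y_m(\cdot,\xi)\|_{L^2_t}\lesssim\mathsf g\mathsf q(\xi)\,\|Y_{lo}\|_-. \tag{6.8}$$
Let $\Pi'=\Pi_{\xi_*-M-1}$. By (3.5) and Corollary 5, for $k=0,1,2$,
$$\|(1-\Pi')V\Pi^kY^\flat\|_++\|(1-\Pi')Y^\flat\|\lesssim\varsigma\|Y_{lo}\|_-. \tag{6.9}$$

**Step 2: the fast part.** Let
$$g=[V,\Pi]Y=(1-\Pi)V\Pi Y-\Pi V(1-\Pi)Y.$$
The spectra of $\Pi$ and $Y_{out}$ are separated by $M-2$. So for any $\delta>0$, (6.7) and (6.9) give
$$\|g\|_+\le C\mathcal R+\delta\|Y_{out}\|_-$$
once $K'$ and $M$ are large.

The function $z=w-\mathcal T\Pi Y$ satisfies the equation of Lemma 9, with sources bounded by $C(\|g\|_++\mathcal R)$. Moreover $\mathcal Iz=W-\Pi Y-(\text{aliases of }\Pi Y)$.

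Each alias is a function with time spectrum in $[-2\Lambda,2\Lambda]$, multiplied by $e^{2\pi iky(t)/h}$ with $k\ne0$. Linearize $y$ inside the convolution that defines $\chi$ or $\chi_1$. The main term vanishes because $\dot y/h\gg\Lambda$. The remainder is $O(\gamma/h)\|w\|\lesssim\mathcal R$. Hence
$$\|\chi_1P_K\mathcal Iz\|_-\lesssim\mathcal R,\qquad\|Y_{out}\|_-\le C_0\|z\|_-+C\mathcal R,$$
where $C_0$ does not depend on $K'$ or $M$. For small $\delta$, Lemma 9 gives
$$\mathcal N(z)+\|z\|_-+\|Y^\sharp\|_-+\|g\|_+\lesssim\mathcal R. \tag{6.10}$$

**Step 3: energy of the slow part.** For $\Phi$ with spectrum in $\mathbb I$,
$$\langle\mathcal L\Phi,\Phi\rangle\ge c_1\langle D\Phi,\Phi\rangle-C\sum_k\langle i\Phi,e_k\rangle^2. \tag{6.11}$$
To see this, conjugate the corresponding consequence of (F1) by $G_0^{1/2}$, and note that $\mathbf 1_{\mathbb I}D^{-1/2}\to G_0^{1/2}$ uniformly.

Put $Y'=(\partial_t+\mu)Y$. Since the time spectrum is bounded, $Y'$ inherits the decomposition of $Y$ and all its bounds. Pair the equation for $\Pi Y$ with $\Pi Y'$:
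$$\big(\tfrac12\partial_t+\mu\big)\langle\mathcal L\Pi Y,\Pi Y\rangle=\tfrac12\langle\dot{\mathcal L}\Pi Y,\Pi Y\rangle-\langle g+\Pi\mathfrak b+\Pi\mathfrak f,\Pi Y'\rangle.$$
We estimate the terms on the right in $L^1_t$.

- The term with $\dot{\mathcal L}$ is $O(\kappa\gamma)\langle D\Pi Y,\Pi Y\rangle$. It is absorbed by (6.11), since $\kappa\gamma\ll\mu$.
- The term with $\mathfrak f$ is $O(\mathcal R\mathcal N)$.
- The term with $g$ is $O(\mathcal R^2)$. For $Y'^\sharp$ this follows from (6.10). For $Y'^\flat$, write it as
$$\langle(1-\Pi)V\Pi Y,(1-\Pi')\Pi Y'^\flat\rangle-\langle(1-\Pi)Y,(1-\Pi')V\Pi^2Y'^\flat\rangle$$
and use (6.9) and (6.10).
- In the term with $\mathfrak b$, we may drop the aliases of $e$ and replace $\Pi^2$ by $1$, at a cost $O(\mathcal R^2)$. This follows from (6.8)–(6.10), because the aliases of $e$ pair with $\mathsf g\mathsf q$ to give at most $h^{-C}e^{-2\pi a/h}\le\varsigma$. Commuting the time filters with $e$ costs another $O(\mathcal R^2)$. What remains involves $W$ only through $\langle iW,e\rangle=O(|c|)$. It is bounded by a constant times
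$$\mathcal C=\iint\langle t-s\rangle^{-2}|\beta(t)||c(s)|\,ds\,dt.$$

Also $\langle i\Pi Y,e\rangle=\chi\langle iW,e\rangle$, up to an error of size $O^*(\varepsilon)$ relative to $w$. Combining (6.11) with (6.10), we obtain
$$\mathcal N\lesssim\mathcal R+\bar c+\mathcal C^{1/2}. \tag{6.12}$$

**Step 4: local decay of low frequencies.** We show that
$$\varsigma\|Y_{lo}\|_-\lesssim h^{1/40}\mathcal N+h^{-1}\bar c+h\big(\|f\|_*+\|\beta\|_{L^2}\big). \tag{6.13}$$
This is trivial for $\mu\ge h^2$, so assume $\mu<h^2$.

Take a time interval $I'$ of length $h^{-2}$, and freeze $p$ on it. Let $\varphi$ be supported in $I'$, with $\|\varphi\|_+\le1$. Solve backwards from zero the continuum equation
$$\partial_t\Phi=(-i\mathcal L_0+\mu)\Phi+P_cP_{K'}\varphi.$$
The form $\langle\mathcal L_0\cdot,\cdot\rangle$ is preserved by $e^{-it\mathcal L_0}$. So (F1) and (F2) give, on $I'$ and on the preceding interval of the same length,
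$$\|\Phi(t)\|_{H^1}^2\lesssim\iint\langle s-s'\rangle^{-1/2}\|\varphi(s)\|_+\|\varphi(s')\|_+\,ds\,ds'\lesssim h^{-1}.$$
Applying $(i\mathcal L_0)^2$ gives the same bound in $H^5$.

By consistency of the discretization,
$$\frac d{dt}\langle iw,\mathcal T\Phi\rangle=\langle iw,\mathcal TP_cP_{K'}\varphi\rangle+O\big(h^2\|w(t)\|+\|f(t)\|+|\beta|\big)\|\Phi\|_{H^5}.$$
Integrate this, averaging the initial time over the preceding interval. The part $(1-P_c)P_{K'}\varphi$ pairs with $iw$ to give $O(|c|+h^2\|w(t)\|)\|\varphi(t)\|_+$. Duality and square summation over the intervals yield
$$\|P_{K'}W\|_-\lesssim h^{1/2}\|w\|+\|c\|_{L^2}+h^{-3/2}\big(\|f\|+\|\beta\|_{L^2}\big).$$
Since $\varsigma\mu_0^{-1/2}\asymp h^{-0.475}$, (6.13) follows.

**Step 5: closing the estimate.** Outside $I$, (6.2) and (6.3) give
$$\|\beta\|_{L^2(\mathbb R\setminus I)}\lesssim\bar c+\varsigma\|w\|_-+o(\mathcal N).$$
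By (6.10), $\|w\|_-\lesssim\|Y_{lo}\|_-+\mathcal R$. Since $c$ is supported within distance $1$ of $I$,
$$\mathcal C\lesssim\bar c\big(\|\beta\|_{L^1(I)}+\|\beta\|_{L^2(\mathbb R\setminus I)}\big).$$
Together with (6.12) and (6.13), these bounds give
$$\mathcal N+\mathcal R\lesssim\mathcal D_I, \tag{6.14}$$
uniformly in $\mu$, whenever $\mathcal N<\infty$.

For $\mu=\mu_1$, finiteness follows from Gronwall's inequality. Suppose it holds for some $\mu\ge\mu_0$. After time $t_1+1$ the extended evolution is homogeneous, with $c=0$. The proof of (6.14), restarted at any later time $s$, gives
$$\mu\int_s^\infty\|w(t)\|^2dt\le C\|w(s)\|^2.$$
So this integral decays like $e^{-\mu s/C}$, and finiteness also holds for $\mu(1-1/(4C))$. Finitely many such steps reach $\mu=\mu_0$. This proves the first assertion.

For (6.4), take $\mu=\mu_0$. By (6.3), (6.8) and (6.10),
$$\|\chi\langle W,\mathsf r\rangle\|_{L^2}\preceq\varepsilon\|Y^\sharp\|_-+\varepsilon^2\|Y_{lo}\|_-+\varepsilon^3\|w\|\preceq\varepsilon\,\mathcal D_I.$$
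On the range of $1-\chi$, convolution with $e^{-\mu_0s}\mathcal K(s)$ has norm $O(\tau^{-l})$ for every $l$. This gives (6.4). ∎

## 7. Proof of Theorem 1

Parts 2 and 3 were proved in §5.1. Let $u_*=U(0)$, which depends only on $\sigma^0$. By (3.1) and Proposition 7, $\|u_*-\psi_{1,v_0}\|_{H^1(h\mathbb Z)}\lesssim h^2$. Let $u$ solve (1.1) with $\|u(0)-u_*\|\le\varepsilon^4$.

**Choice of the trajectory.** The wake construction needs a smooth trajectory, so we replace the usual orthogonality conditions by a delayed feedback. Fix $\varphi\in C_c^\infty(1,2)$ with integral $1$, and put
$$\mathcal K(s)=\tau^{-1}\varphi(s/\tau)e^{sJ}.$$
Let $w=u-U$, and define $c$ and $b$ as in §6.1. For $t\le0$ extend $b$ as $c(0)\delta_0$. We set
$$\beta=\mathcal K*b.$$
Because of the delay $\tau$, this determines $\sigma$, $U$ and $w$ step by step, as long as $\sigma$ stays admissible. Solving $\dot c=Jc+b-\beta$ gives
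$$c(t)=\int_0^{2\tau}\Big(1-\int_0^{s/\tau}\varphi\Big)e^{sJ}b(t-s)\,ds. \tag{7.1}$$

**Bootstrap.** Assume that on $[0,t_*]$ the trajectory is admissible and $\|w(t)\|\le\varepsilon^{5/2}$. By Proposition 7, $w$ solves (6.1) with $f=f_1+f_2$, where
$$\|f_1\|_{L^2L^2}\preceq\tau^5\varepsilon^4=\varepsilon^{3.95},\qquad\|f_2(t)\|\lesssim\gamma(t)\|w(t)\|.$$
Here $f_2=-V_{U-\mathcal TQ}\,w$. The term $f_1$ contains $\mathcal E_U$, the terms nonlinear in $w$, and a potential of size $O^*(\varepsilon^3)$ applied to $w$.

By (6.2), (6.3) and (7.1),
$$\sup|c|\preceq\tau^2\varepsilon^{7/2}=\varepsilon^{3.48}.$$
We also have $\|\beta\|_{L^1}\preceq\varepsilon^{9/4}$ and $\|f_1\|_{L^1L^2}\preceq\varepsilon^{2.95}$.

On each full window the speed drops by an amount comparable to $h^{3/4}$. So $[0,t_*]$ is covered by $O(h^{-3/4})$ windows. On each of them $\int_I\gamma\lesssim h^{3/4}$, so $f_2$ can be absorbed, and Proposition 8 gives
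$$\sup_I\|w(t)\|\lesssim\mathcal D_I\lesssim\|w(t_0)\|+\varepsilon^{2.86}.$$
The accumulated factor is $C^{h^{-3/4}}=e^{o(1/h)}$. Therefore $\sup_{[0,t_*]}\|w(t)\|\le\varepsilon^{2.8}$, and $\mathcal D_I\le\varepsilon^{2.8}$ on every window.

Next, $\beta^{(l)}=\mathcal K^{(l)}*b$, with $\|\mathcal K^{(l)}\|_{L^1}\lesssim\tau^{1-l}$. The error terms in (6.2) are $O^*(\varepsilon^{7/2})$ in $L^2_t$, and $c(0)=O(\varepsilon^4)$. For the main term in (6.2) we use (6.4). On the first $2\tau$ time units of each window we use instead the pointwise bound $O^*(\varepsilon^{7/2})$. This yields
$$\|\beta^{(l)}\|_{L^2(0,t_*)}\preceq\tau^{2-l}\varepsilon^{7/2}=\tau^{-l}\varepsilon^{3.48}\qquad(l\le10^4).$$

Both bootstrap assumptions are strictly improved, so they hold up to time $T$.

**Conclusion.** Write
$$u=\mathcal TQ+(U-\mathcal TQ)+w.$$
By (3.1) and (5.3), $\mathcal TQ$ is within $O(h^2)$ of $e^{i\theta^0}\psi_{m^0,v^0}(\cdot-y^0)$ in both norms. By Proposition 7, $U-\mathcal TQ$ is exponentially small pointwise and is $O(h^{1/2})$ in $\|\cdot\|$. The remainder $w$ is exponentially small in both norms. This proves part 1, with the parameters of the reference trajectory. ∎
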